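\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\ep}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\diam}{\operatorname{diam}}

\begin{document}

\title{Low-distortion embeddings of graphs of bounded treewidth into
non-superreflexive Banach spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that finite weighted graphs embed into every non-superreflexive
Banach space with distortion bounded in terms of their treewidth alone.
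The case of treewidth two solves the problem of Johnson and Schechtman
(2009) on series-parallel graphs. The proof combines equal-signs-additive
sequences with random rearrangements of coordinates in $\ell_1$. We also
lower the distortion bound of Ostrovskii and Randrianantoanina for
diamonds of arbitrary finite branching from $8+\ep$ to $2+\ep$, where the
constant $2$ is best possible.
\end{abstract}

{\small\noindent{\bf Keywords:} diamond graph; equal-signs-additive
sequence; series-parallel graph; superreflexive Banach space; treewidth}

\section{Introduction}

Which families of finite metric spaces embed with uniformly bounded
distortions into every non-superreflexive Banach space? Embeddability
into $\ell_1$ is necessary. It is not sufficient, since Hamming cubes do
not embed in this way into the nonreflexive space of type $2$ of James
\cite{BMW86,Jam78}. The purpose of this paper is to prove that every
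family of weighted graphs of bounded treewidth has the required property
(Theorem~\ref{T:Main}). We also find the optimal distortion bound for the
family of all finitely branching diamonds (Theorem~\ref{T:Sharp}).

The question comes from the study of metric characterizations of
superreflexivity. A family of metric spaces is a set of
\emph{test-spaces} for superreflexivity if the Banach spaces into which
it embeds with uniformly bounded distortions are exactly the
non-superreflexive ones. Binary trees form such a set (Bourgain
\cite{Bou86}), as do binary diamonds and binary Laakso graphs (Johnson
and Schechtman \cite{JS09}).

\begin{definition}[cf.\ \cite{LR10,OR17}]
Let $k\ge2$, and let $D_{0,k}$ and $L_{0,k}$ be single edges, with
endpoints called the \emph{bottom} and the \emph{top}. The \emph{diamond}
$D_{n,k}$ consists of $k$ branches joined in parallel, each made of two
copies of $D_{n-1,k}$ in series. The \emph{Laakso graph} $L_{n,k}$ is
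obtained by performing the same construction with $L_{n-1,k}$ and then
attaching one more copy of $L_{n-1,k}$ in series at each end. All edges
have length $1$.
\end{definition}

Ostrovskii and Randrianantoanina \cite{OR17} introduced the
equal-signs-additive (ESA) sequences of Brunel and Sucheston into this
subject. Their main theorem says that every $D_{n,k}$ embeds into every
non-superreflexive space with distortion at most $8+\ep$, and they
obtained the same bound for $L_{n,k}$. Swift \cite{Swi18} extended the
method to bundle graphs, a class of highly symmetric series-parallel
graphs. His bound depends on a parameter of the graph, and for diamonds
it is again $8+\ep$. Further characterizations use lamplighter groups
\cite{OR19} and Laakso spaces \cite{BW25}. As far as we know, the
following problem, highlighted in \cite{OR17}, has remained open.

\begin{problem}[{\cite[Remark 6]{JS09}}]\label{P:JS}
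Does every non-superreflexive Banach space contain bilipschitz images of
all series-parallel graphs, with a common bound on the distortions?
\end{problem}

We solve it for a much wider class of graphs.

\begin{definition}
A \emph{tree decomposition} of a graph is a family $(B_t)_{t\in T}$ of
sets of vertices, called \emph{bags}, indexed by the nodes of a tree $T$,
such that each edge lies in a bag and, for each vertex $x$, the set
$\{t:x\in B_t\}$ is nonempty and connected. The \emph{treewidth} of the
graph is the least possible value of $\max_t|B_t|-1$.
\end{definition}

Our first main result is

\begin{theorem}\label{T:Main}
For every integer $w\ge1$ there is a constant $C(w)$ such that every
finite connected graph of treewidth at most $w$, with arbitrary positive
edge lengths, embeds into every non-superreflexive Banach space with
distortion at most $C(w)$. One can take
$C(w)\le\exp\big(Aw^3\log(w+1)\big)$, where $A$ is an absolute constant.
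\end{theorem}

Series-parallel graphs have treewidth at most $2$, and the graphs which
exclude a fixed planar graph as a minor have bounded treewidth
\cite{RS86}. Together with Bourgain's theorem this gives

\begin{corollary}\label{C:Main}
{\bf(1)} The answer to Problem~\ref{P:JS} is positive, and the bound does
not depend on the Banach space.

{\bf(2)} For every planar graph $H$, the finite connected weighted graphs
with no $H$-minor embed into every non-superreflexive space with
distortion bounded in terms of $H$.

{\bf(3)} For every $w\ge1$, the finite connected weighted graphs of
treewidth at most $w$ form a set of test-spaces for superreflexivity.
\end{corollary}

The proof has two parts. The first (Proposition~\ref{P:Transfer}) is an
abstract and sharpened form of the block construction of \cite{OR17}. It
reduces the problem to finding a random map into $\R^n$ which is always
Lipschitz in the $\ell_1$-norm and which, on average, separates points in
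a norm equivalent to the summing norm. The second part is the
construction of such a map.

The special case $X=\ell_1$ of Theorem~\ref{T:Main} is due to Gupta,
Newman, Rabinovich, and Sinclair \cite{GNRS04} for $w=2$. For general $w$
it was proved, without an explicit constant, in a recent preprint of
OpenAI \cite{OAI-tw}, to which our construction owes a great deal. We
take from it the idea of carrying a bounded number of Lipschitz functions
down the decomposition, the operation that we call an exchange, the
quadratic invariant in Lemma~\ref{L:Upper}, the bounded lists of reserved
functions, and the use of gaps between heights. Our list rule and
Lemma~\ref{L:Survive} are a quantitative variant of the ``youngest
reservation'' argument outlined in \cite[Section 1.2]{OAI-tw}.

The new difficulty is that the summing norm depends on the order of the
coordinates, so that a difference which is large in $\ell_1$ may cancel
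almost completely. We overcome it by repeatedly sorting the coordinates
on dyadic blocks, in random directions. The separation of two vertices
can then be traced to a single coin toss (Lemma~\ref{L:Coin}). This
operation extends the random choice of halves used for diamonds in
\cite{OR17}; a different scale-by-scale randomization, for $L_1$-valued
maps, appears in \cite{CK13}. We prove everything that we use from
\cite{OAI-tw}, and we need neither the Markov flow theorem nor the padded
decompositions on which that paper relies.

Our second main result sharpens the constant in the main theorem of
\cite{OR17}.

\begin{theorem}\label{T:Sharp}
Let $X$ be a non-superreflexive Banach space and $\ep>0$. All graphs
$D_{n,k}$ and $L_{n,k}$ embed into $X$ with distortion at most $2+\ep$.
\end{theorem}

The number $2$ cannot be lowered, because Lee and Raghavendra \cite{LR10}
proved that the supremum of the $\ell_1$-distortions of the graphs
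$D_{n,k}$ equals $2$. For $k=2$ the bound $2+\ep$ was obtained by Pisier
\cite[Theorem 13.17]{Pis16} for diamonds, and by Dilworth, Kutzarova, and
Stankov \cite{DKS22} for Laakso graphs.

It is asked in \cite{OR17} whether the graphs excluding some fixed minor
can fail to embed uniformly into some non-superreflexive space. By
Corollary~\ref{C:Main} such a minor cannot be planar. In view of the
embedding of planar graphs into $\ell_1$ in \cite{OAI-pl}, the next case
is the following, which our method does not settle.

\begin{problem}
Do all finite weighted planar graphs embed into every non-superreflexive
space with uniformly bounded distortions?
\end{problem}

\section{Preliminaries}

Banach spaces are regarded as real. Graphs are finite and connected and
carry the shortest path metric $d$. The \emph{distortion} of an injective
map $f$ is $\operatorname{Lip}(f)\operatorname{Lip}(f^{-1})$.

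\subsection{Equal-signs-additive sequences}

We identify a finitely supported vector in a space with a basis with its
string of coefficients. A basis is ESA if replacing two adjacent
coefficients of the same sign by their sum preserves the norm. We use the
results of Brunel and Sucheston in the following form; see
\cite[Lemma 2.2 and Theorem 2.3]{OR17}, applied to a nonreflexive space
finitely representable in $X$.

\begin{theorem}[\cite{BS75,BS76}]\label{T:BS}
For every non-superreflexive space $X$ there is a Banach space $E$ with
an {\rm ESA} basis $\{e_i\}$ such that, for every $\ep>0$, every
finite-dimensional subspace of $E$ is $(1+\ep)$-isomorphic to a subspace
of $X$. Every {\rm ESA} basis has the following properties:
\begin{itemize}
\item[\rm(IS)] inserting or deleting zero coefficients preserves the norm;
\item[\rm(SA)] replacing consecutive coefficients by their sum does not
increase the norm.
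\end{itemize}
\end{theorem}

\subsection{Rooted tree decompositions}\label{S:Trees}

We shall assume that all bags are nonempty, that $T$ is finite and has a
root $o$, and that
\begin{equation}\label{E:Slow}
|B_o|=1,\qquad |B_t\setminus B_s|\le1\quad\text{if $s$ is the parent of $t$}.
\end{equation}
This can be arranged without enlarging the bags. Attach a new root whose
bag is one vertex of the adjacent bag. Then, whenever
$B_t\setminus B_s=\{x_1,\dots,x_q\}$, insert the bags
$(B_s\cap B_t)\cup\{x_1,\dots,x_i\}$, $1\le i<q$, between $s$ and $t$.

Each node counts as its own ancestor and descendant. Of two ancestors of
a node, the one closer to the root is called \emph{older}. A \emph{rooted
path} is a path in $T$ starting at $o$. When such a path is fixed, we
denote its nodes simply by $0,1,\dots,n$. We use the standard separation
property of bags \cite[Section 12.3]{Die00}:

\begin{observation}\label{O:Sep}
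Let $0,\dots,n$ be a rooted path, $u\in B_n$, and $a\le j\le n$. Every
path in the graph from $B_a$ to $u$ meets $B_j$. In particular,
$d(u,B_j)\le d(u,B_a)$.
\end{observation}

\section{From random maps to spaces with an ESA basis}

For $z\in\R^n$ let $z^+$ be its positive part, and put
\[
\|z\|_J=\max_{0\le j\le n}\Big|\sum_{i\le j}z_i-\sum_{i>j}z_i\Big|.
\]
These are the patterns of signs from the definition of $J$-convexity,
cf.\ \cite{DKS22}. We have $|\sum_iz_i|\le\|z\|_J\le\|z\|_1$, and
inserting zero coordinates does not change $\|z\|_J$.

\begin{proposition}\label{P:Transfer}
Let $M$ be a finite set and let $\Phi:M\to\R^n$ be a random map with
finitely many possible outcomes. Put
\[
\Delta(x,y)=\E\|\Phi(x)-\Phi(y)\|_J,\qquad
U(x,y)=\max\|(\Phi(x)-\Phi(y))^+\|_1,
\]
where the maximum is over the outcomes. For every non-superreflexive
space $X$ and every $\ep\in(0,1)$ there is a map $f:M\to X$ such that
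\[
(1-\ep)\Delta(x,y)\le\|f(x)-f(y)\|\le U(x,y)+U(y,x)\qquad(x,y\in M).
\]
\end{proposition}

\begin{proof}
Since $\ep$ is arbitrary, it suffices to construct a map into the space
$E$ of Theorem~\ref{T:BS}, with $(1-\ep)^3$ in place of $1-\ep$. Put
$h_\nu=e_{2\nu-1}-e_{2\nu}$ and $\beta_q=\|h_1+\dots+h_q\|$. By (SA) and
(IS), deleting terms of a sum $\sum a_\nu h_\nu$ does not increase its
norm. In particular, $(\beta_q)$ is nondecreasing.

Suppose first that $\beta=\sup_q\beta_q<\infty$. Then
\[
\beta_1\max|a_\nu|\le\Big\|\sum a_\nu h_\nu\Big\|\le2\beta\max|a_\nu|,
\]
so $E$ contains an isomorphic copy of $c_0$. By the theorem of James
\cite{Jam64} it contains $(1+\ep)$-isomorphic copies of $c_0$. The finite
pseudometric $\Delta$ is realized exactly in $c_0$ by
$x\mapsto(\Delta(x,y))_{y\in M}$, and $\Delta(x,y)\le U(x,y)+U(y,x)$.
This settles the case.

Suppose now that $\beta_q\to\infty$. Choose outcomes
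$\Phi_1,\dots,\Phi_p$, with repetitions allowed, such that
\[
\frac1p\sum_{i=1}^p\|\Phi_i(x)-\Phi_i(y)\|_J\ge(1-\ep)\Delta(x,y)
\qquad(x,y\in M).
\]
Fix an integer $R\ge1/\ep$ and put $P=pR$. Let $Y(x)$ be the string
consisting of $R$ copies of $(\Phi_1(x),-\Phi_1(x))$, followed by $R$
copies of $(\Phi_2(x),-\Phi_2(x))$, and so on. For a large integer $L$,
define
\[
f(x)=\beta_{PL}^{-1}\,\big(\underbrace{Y(x),\dots,Y(x)}_{L}\big)\in E.
\]

\emph{Upper estimate.} If $z_1,\dots,z_{PL}\in\R^n$ are nonnegative, then
\begin{equation}\label{E:Pos}
\|(z_1,-z_1,\dots,z_{PL},-z_{PL})\|\le\beta_{PL}\max_\nu\|z_\nu\|_1.
\end{equation}
Indeed, by homogeneity and convexity it is enough to consider the case
where each $z_\nu$ is zero or a unit coordinate vector. By (IS), the left
side is then $0$ or $\beta_q$ for some $q\le PL$. The upper estimate
follows by applying \eqref{E:Pos} separately to the positive and to the
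negative parts of the vectors $\Phi_i(x)-\Phi_i(y)$.

\emph{Lower estimate.} Fix $x,y$. Split $z=\Phi_i(x)-\Phi_i(y)$ as
$(z',z'')$ at a place where the maximum defining $\|z\|_J$ is attained.
One of the strings $(z'',-z')$ and $(-z'',z')$ has sum $\|z\|_J$, and
each of them has at least $R-1$ disjoint occurrences in $R$ consecutive
copies of $(z,-z)$. Hence $Y(x)-Y(y)$ can be divided into consecutive,
possibly empty, intervals with sums $b_0,c_1,b_1,\dots,c_P,b_P$, where
\[
c:=\frac1P\sum_{\nu=1}^Pc_\nu\ge(1-\ep)^2\Delta(x,y).
\]
The total of all these sums is zero. Let $Z$ consist of $L$ copies of
\[
(c_1,b_1,\dots,c_{P-1},b_{P-1},c_P,b_P+b_0).
\]
By (SA) and (IS),
$\beta_{PL}\|f(x)-f(y)\|\ge\|Z\|-2|b_0|\,\|e_1\|$.

The average of the shifts of $Z$ by $0,2,\dots,2P-2$ places has norm at
most $\|Z\|$. It differs from $c(h_1+\dots+h_{PL})$ in at most $4P$
coordinates, by amounts bounded independently of $L$. Therefore
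\[
\|f(x)-f(y)\|\ge c-C_{x,y}/\beta_{PL},
\]
where $C_{x,y}$ does not depend on $L$. For large $L$ this gives the
required estimate for all pairs with $\Delta(x,y)>0$. For the other pairs
there is nothing to prove.
\end{proof}

\section{Warmup: diamonds and Laakso graphs -- Proof of
Theorem~\ref{T:Sharp}}

We define \emph{balanced graphs}, each with a bottom, a top, and a
height, by the following rules.
\begin{enumerate}
\item An edge of length $1$ is balanced, of height $1$.
\item A series composition of two balanced graphs is balanced, and its
height is the sum of their heights.
\item A parallel composition of finitely many branches, each of which is
a series composition of two balanced graphs of height $h$, is balanced,
of height $2h$.
\end{enumerate}
The graphs $D_{n,k}$ and $L_{n,k}$ are balanced. Let $\lambda(x)$ be the
distance from $x$ to the bottom. In a balanced graph of height $h$ the
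distance from $x$ to the top is $h-\lambda(x)$, and the values of
$\lambda$ at adjacent vertices differ by $1$.

\begin{lemma}\label{L:Balanced}
A balanced graph of height $h$ admits a random map $\Phi$ into
$\{0,1\}^h$ such that:
\begin{itemize}
\item[\rm(a)] the bottom is always sent to $\mathbf0=(0,\dots,0)$ and the
top to $\mathbf1=(1,\dots,1)$;
\item[\rm(b)] if $xy$ is an edge and $\lambda(y)=\lambda(x)+1$, then
$\Phi(y)-\Phi(x)$ is always a unit coordinate vector;
\item[\rm(c)] $\E\|\Phi(x)-\Phi(y)\|_J\ge\frac12d(x,y)$ for all $x,y$.
\end{itemize}
\end{lemma}

\begin{proof}
We use induction, the case of an edge being trivial. Note that by (a) and
(b) the coordinates of $\Phi(x)$ add up to $\lambda(x)$, so that always
\begin{equation}\label{E:Level}
\|\Phi(x)-\Phi(y)\|_J\ge|\lambda(x)-\lambda(y)|.
\end{equation}

Let $G_2$ be placed in series above $G_1$, and let $\Phi_1,\Phi_2$ be
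their maps. The \emph{direct} map equals $(\Phi_1,\mathbf0)$ on $G_1$ and
$(\mathbf1,\Phi_2)$ on $G_2$. The \emph{reversed} map equals
$(\mathbf0,\Phi_1)$ on $G_1$ and $(\Phi_2,\mathbf1)$ on $G_2$. Both
satisfy (a) and (b). They satisfy (c) by induction if $x,y$ lie in the
same $G_i$, and by \eqref{E:Level} otherwise.

For a parallel composition of height $2h$, choose the direct or the
reversed map on each branch by an independent fair coin. We only need to
check (c) for $x,y$ in different branches. Put
$\mu(x)=\min\{\lambda(x),2h-\lambda(x)\}$. The sum of the first $h$
coordinates of $\Phi(x)$ minus the sum of the last $h$ equals $\mu(x)$
for the direct map and $-\mu(x)$ for the reversed one. So with
probability $\frac12$ the two coins differ and
$\|\Phi(x)-\Phi(y)\|_J\ge\mu(x)+\mu(y)$. Using \eqref{E:Level} when they
agree, we get
\[
2\,\E\|\Phi(x)-\Phi(y)\|_J\ge\mu(x)+\mu(y)+|\lambda(x)-\lambda(y)|.
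\]
If $\lambda(x)$ and $\lambda(y)$ lie on the same side of $h$, then
$d(x,y)\le\mu(x)+\mu(y)$. Otherwise the right side equals $2h$, which is
at least $d(x,y)$.
\end{proof}

Apply Proposition~\ref{P:Transfer} to this map. By (b),
$U(x,y)+U(y,x)=1$ for each edge $xy$, so $f$ is $1$-Lipschitz. By (c),
its distortion is at most $2/(1-\ep)$. Since $\ep$ is arbitrary,
Theorem~\ref{T:Sharp} follows.\qed

\section{Embedding graphs of bounded treewidth -- Proof of
Theorem~\ref{T:Main}}

Fix a weighted graph with vertex set $V$, $|V|\ge2$, and a tree
decomposition as in Section~\ref{S:Trees}, with bags of size at most
$k=w+1$. Rescale the metric so that distinct vertices are at distance at
least $256k$. We use the constants
\begin{equation}\label{E:Const}
m=2k^2,\quad N=k!+m,\quad K=2kN^2,\quad
\eta=\frac1{2^{13}kK},\quad \theta=\eta^{4m+5}.
\end{equation}

The plan is as follows. We move down the tree, carrying $N$ Lipschitz
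functions on $V$. Each function selects, for each vertex, an initial
segment of its own row of coordinates. At every node we create a new
random function and rearrange the rows, without changing the images of
the vertices already treated. A list of at most $m$ ancestors records
which functions must be left untouched.

\subsection{Description of the ingredients}

\subsubsection{Functions attached to a bag}

For $t\in T$ and $b\in B_t$ put
\[
\varphi_{t,b}(x)=\min\{d(x,b),\,2d(x,B_t)\},\qquad
d_t(x,y)=\max_{b\in B_t}|\varphi_{t,b}(x)-\varphi_{t,b}(y)|.
\]
The functions $\varphi_{t,b}$ are $2$-Lipschitz and vanish on $B_t$, and
$d_t$ is a pseudometric.

\begin{lemma}\label{L:Geom}
{\rm(a)} $|d(x,B_t)-d(y,B_t)|\le d_t(x,y)\le2d(x,y)$.

{\rm(b)} If $d(x,y)\ge3d(x,B_t)$, then $d_t(x,y)\ge\frac13d(x,B_t)$.

{\rm(c)} Let $0,\dots,n$ be a rooted path, $u\in B_n$, and $a\le j\le n$.
Let $p$ be a point of $B_j$ nearest to $u$. If no $q\in B_j$ satisfies
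\[
\tfrac13d(u,B_j)\le d(p,q)\le4d(u,B_a),
\]
then $d_a(u,z)\ge\frac13d(u,B_j)$ for all $z\in B_j$.
\end{lemma}

\begin{proof}
(a) holds because the functions are $2$-Lipschitz and
$\min_b\varphi_{t,b}=d(\cdot,B_t)$.

(b) Let $\rho=d(x,B_t)=d(x,b)$, where $b\in B_t$. If
$d(y,B_t)\le2\rho/3$, use (a). Otherwise, since $d(y,b)\ge2\rho$, we have
$\varphi_{t,b}(y)\ge4\rho/3$, while $\varphi_{t,b}(x)=\rho$.

(c) Put $\rho=d(u,B_a)$ and $r=d(u,B_j)\le\rho$. A shortest path from
$B_a$ to $u$ meets $B_j$ at some vertex $y$. Then $d(y,B_a)\le\rho-r$ and
$d(p,y)\le2\rho$, so the assumption gives $d(p,y)<r/3$. Let $z\in B_j$.
If $d(p,z)<r/3$, then $d(z,B_a)\le\rho-r/3$, and (a) applies. Otherwise
$d(p,z)>4\rho$, so $d(u,z)\ge3\rho$, and (b) applies.
\end{proof}

\subsubsection{Lists of ancestors}

Put $\cL_o=\{o\}$. If $t$ has parent $s$, let $\cL_t$ consist of $o$, of
$t$, and of the following nodes. For each ordered pair of distinct
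vertices $p,q\in B_t$ and each of the two radii
\begin{equation}\label{E:Radii}
\Lambda=\eta\,d(p,q),\qquad \Lambda=\eta^{-2}d(p,q),
\end{equation}
include the oldest $a\in\cL_s\cup\{t\}$ with $d(p,B_a)\le\Lambda$. Such a
node exists, since $p\in B_t$. The lists are not random.

\begin{observation}\label{O:Lists}
We have $|\cL_t|\le2+2k(k-1)\le m$. If $a\in\cL_t$, then $a$ is an
ancestor of $t$ and belongs to the list of every node between $a$ and $t$.
\end{observation}

\subsubsection{States, shuffles, and exchanges}

Fix a power of two $L\ge8k|T|\diam V$. A \emph{state} consists of
functions $F_1,\dots,F_N:V\to\{0,\dots,L\}$, called \emph{heights}, and
of an $N\times L$ array $W$ which contains each of the \emph{labels}
$1,\dots,NL$ exactly once. A state defines the map
\[
\Psi(x)=\sum_{i=1}^N\ \sum_{1\le\nu\le F_i(x)}e_{W(i,\nu)}\in\{0,1\}^{NL},
\]
where $e_1,\dots,e_{NL}$ now denote the unit vectors of $\R^{NL}$. Clearly
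\begin{equation}\label{E:l1}
\|\Psi(x)-\Psi(y)\|_1=\sum_{i=1}^N|F_i(x)-F_i(y)|.
\end{equation}
We describe two operations on states which preserve $\Psi$ on a given bag
$B$.

\medskip\noindent{\bf Shuffle relative to $B$.}
A \emph{block} is a set of positions $\{c+1,\dots,c+\tau\}$ in one row,
where $\tau\ge2$ is a power of two dividing $c$. Such a block in row $i$
is \emph{free} if no $x\in B$ satisfies $c<F_i(x)<c+\tau$. We go through
the free blocks from the longest to the shortest. In each we sort the
labels increasingly or decreasingly, according to a fair coin attached to
that block. Blocks of equal length are disjoint, so the order among them
is irrelevant. The heights are not changed.

For $x\in B$, the first $F_i(x)$ positions of row $i$ either contain a
given free block or miss it. Thus $\Psi$ is preserved on $B$.

\medskip\noindent{\bf Exchange relative to $B$.}
Call two distinct rows $i,i'$ \emph{compatible} if $B$ has an enumeration
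along which both $F_i$ and $F_{i'}$ are nondecreasing. Given such rows
and an integer-valued function $g$ vanishing on $B$, replace their
heights by
\begin{equation}\label{E:Exchange}
\widetilde F_i=\Big\lfloor\frac{F_i+F_{i'}}2\Big\rfloor+g,\qquad
\widetilde F_{i'}=\Big\lceil\frac{F_i+F_{i'}}2\Big\rceil-g.
\end{equation}
(In our application these will take values in $\{0,\dots,L\}$.) The new
heights are nondecreasing along the same enumeration of $B$, and they
have the same sum as the old ones.

The heights of the vertices of $B$ cut each of the two rows into $|B|+1$
consecutive segments, some possibly empty. For every $\nu$, the two
$\nu$-th segments have the same total length before and after the
replacement. Move the labels of the two old $\nu$-th segments to the two
new ones, keeping the lexicographic order of positions. This preserves
$\Psi$ on $B$ and does not involve any other row.

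\subsection{Definition of the map}

We use the following independent random variables: an integer $\sigma$,
uniform in $\{0,\dots,L/4-1\}$; numbers $\xi_{t,b}$, uniform in $[0,1]$,
for $t\in T$ and $b\in B_t$; and a fair coin for every pair consisting of
a node and a block. Put
\[
g_t=\Big\lfloor\sum_{b\in B_t}\xi_{t,b}\,\varphi_{t,b}\Big\rfloor.
\]

At the root, start with a fixed array and with all heights identically
equal to $L/2+\sigma$, and perform Steps 2 and 3 below. At a node $t$
with parent $s$, start with the final state of $s$ and perform all three
steps.
\begin{enumerate}
\item Shuffle relative to $B_s$, using the coins of $t$.
\item For $x\in B_t$ put $\Phi(x)=\Psi(x)$.
\item Among the rows other than $i(a)$, $a\in\cL_t\setminus\{t\}$, take
the lexicographically first pair $i<i'$ which is compatible relative to
$B_t$. Perform the exchange \eqref{E:Exchange} relative to $B_t$ with
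$g=g_t$. Put $i(t)=i$ and $H_t=\widetilde F_i$.
\end{enumerate}

In Step 3 at least $N-m+1>k!$ rows are available, so a compatible pair
exists. Each exchange moves the largest and the smallest value of the
heights outwards by at most $k\diam V$. By the choice of $L$, all heights
stay in $\{0,\dots,L\}$.

Step 3 at $s$ and Step 1 at its child $t$ both preserve $\Psi$ on $B_s$.
Hence $s$ and $t$ assign the same value to each vertex of $B_s\cap B_t$.
The nodes whose bags contain a given vertex form a connected set, so the
random map $\Phi:V\to\{0,1\}^{NL}$ is well defined. The next statements
follow directly from the construction.

\begin{observation}\label{O:Dep}
{\rm(a)} The rows chosen in Step {\rm3}, and the functions $F_i-\sigma$ at
every stage, depend only on the variables $\xi$.

{\rm(b)} The function $H_a-g_a$ does not depend on the variables
$\xi_{a,b}$, $b\in B_a$.

{\rm(c)} If $a\in\cL_t$, then row $i(a)$ takes part in no exchange at the
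nodes following $a$ on the path to $t$, including $t$. Its height there
remains $H_a$.
\end{observation}

\subsection{An estimate for the distortion}

Put $\Delta(x,y)=\E\|\Phi(x)-\Phi(y)\|_J$. This is a pseudometric on $V$.

\subsubsection{The upper estimate}

\begin{lemma}[cf.\ \cite{OAI-tw}]\label{L:Upper}
For every outcome and all $x,y\in V$ we have
$\|\Phi(x)-\Phi(y)\|_1\le Kd(x,y)$. In particular, $\Delta\le Kd$.
\end{lemma}

\begin{proof}
Fix $x\ne y$, and put $\alpha_i=F_i(x)-F_i(y)$ and $\lambda=3kd(x,y)$. We
claim that in every state of the construction
\begin{equation}\label{E:Quad}
\Big|\sum_{i\in S}\alpha_i\Big|\le\lambda|S|(N-|S|)
\qquad\text{for all }S\subseteq\{1,\dots,N\}.
\end{equation}
Initially all $\alpha_i$ vanish. An exchange of rows $i,i'$ preserves
$\alpha_i+\alpha_{i'}$, and the new values satisfy
\[
|\widetilde\alpha_i-\widetilde\alpha_{i'}|
\le2|g_t(x)-g_t(y)|+1\le4kd(x,y)+3\le2\lambda.
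\]
Only sets $S$ containing exactly one of $i,i'$ are affected. For such a
set the new sum is within $\lambda$ of the average of the old sums over
$S\setminus\{i,i'\}$ and $S\cup\{i,i'\}$. With $q=|S|$, its modulus is
therefore at most
\[
\frac\lambda2\big[(q-1)(N-q+1)+(q+1)(N-q-1)\big]+\lambda=\lambda q(N-q).
\]
This proves \eqref{E:Quad}.

Applying \eqref{E:Quad} to the positive and to the negative terms gives
$\sum_i|\alpha_i|\le\lambda N^2/2\le Kd(x,y)$. By \eqref{E:l1} the lemma
holds when $x,y$ share a bag, in particular for edges. The general case
follows by summing along a shortest path.
\end{proof}

\subsubsection{The effect of one coin}

\begin{lemma}\label{L:Coin}
Let $0,\dots,n$ be a rooted path, $u\in B_n$, $a\in\cL_{n-1}$, and
$a\le j<n$. Let $v\in V$ and $Z\subseteq V$ satisfy one of the conditions:
\begin{itemize}
\item[\rm(A)] $v$ lies in the bag of a node which is not a descendant of
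$j+1$, and $Z=B_j$;
\item[\rm(B)] $v\in B_n$ and $Z=B_j\cup\{v\}$.
\end{itemize}
If $\delta\ge32k$ and $d_a(u,z)\ge\delta$ for all $z\in Z$, then
$\Delta(u,v)\ge\delta/(256k)$.
\end{lemma}

\begin{proof}
Let $\tau$ be the power of two with $\delta/(16k)<\tau\le\delta/(8k)$.
Then $\tau\ge4$, and $\tau$ divides $L/4$ because $\delta\le2\diam V$.

\emph{The heights.} Let $z\in Z$. The integer $H_a(u)-H_a(z)$ differs by
less than $1$ from
\begin{equation}\label{E:Linear}
(H_a-g_a)(u)-(H_a-g_a)(z)
+\sum_{b\in B_a}\xi_{a,b}\big(\varphi_{a,b}(u)-\varphi_{a,b}(z)\big).
\end{equation}
Some $\xi_{a,b}$ has a coefficient of modulus at least $\delta$ here. By
Observation~\ref{O:Dep}(b), conditionally on all other variables,
\eqref{E:Linear} is uniformly distributed on an interval of length at
least $\delta$. Hence $|H_a(u)-H_a(z)|\le\tau-1$ has probability at most
$2\tau/\delta\le1/(4k)$. Since $|Z|\le2k$, the event
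\[
|H_a(u)-H_a(z)|\ge\tau\quad\text{for all }z\in Z
\]
has probability at least $\frac12$.

By Observation~\ref{O:Dep}(a), this event depends only on the variables
$\xi$, and conditionally on them $H_a(u)$ is uniform modulo $\tau$. So
with probability at least $\frac14$ there is a multiple $c$ of $\tau$
such that
\begin{equation}\label{E:Gap}
c+\frac\tau4\le H_a(u)\le c+\frac{3\tau}4,\qquad
H_a(z)\notin(c,c+\tau)\quad(z\in Z).
\end{equation}
Fix values of $\sigma$ and $\xi$ for which this happens. All heights, all
free blocks, and all choices of rows are now determined, and only the
coins remain random.

\emph{The coin.} Let $I$ be the block $\{c+1,\dots,c+\tau\}$ in row
$i(a)$. Let $l\in\{j,\dots,n-1\}$ be the largest index such that
$H_a(B_l)$ misses $(c,c+\tau)$. It exists by \eqref{E:Gap}. By
Observation~\ref{O:Dep}(c), the block $I$ is free in the shuffle at the
node $l+1$, and is not free in the shuffles at the nodes $l+2,\dots,n$.
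Fix all coins except the coin of $I$ at the node $l+1$, and compare the
two resulting runs of the construction.

Immediately after this coin is used, the two arrays agree outside $I$.
The block $I$ contains the same set of labels in both. Let $C^-$ consist
of the $\tau/2$ smallest of these labels, and let $C^+$ consist of the
others. The first half of $I$ holds $C^-$ in the first run and $C^+$ in
the second.

This description remains valid until Step 2 at the node $n$. Indeed, no
block containing $I$ is sorted in the meantime. So every block which is
sorted either is disjoint from $I$ or lies in one half of $I$. Moreover,
the exchanges at the nodes $l+1,\dots,n-1$ do not involve row $i(a)$.

Let $\Phi'$ and $\Phi''$ be the maps produced by the two runs. Then
$\Phi'(v)=\Phi''(v)$. In case (A) this is because the value at $v$ is
assigned at a node which the coin does not influence. In case (B) it is
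because the first $H_a(v)$ positions of row $i(a)$ contain $I$ or miss
it.

On the other hand, $u$ receives the labels in the first $h=H_a(u)-c$
positions of $I$. The number of these positions in the first half of $I$
exceeds the number in the second half by $\min\{h,\tau-h\}\ge\tau/4$. The
vector $\Phi'(u)-\Phi''(u)$ is supported on $C^-\cup C^+$. Cutting it
after the coordinate $\max C^-$, we get
\[
\|\Phi'(u)-\Phi''(u)\|_J\ge2\min\{h,\tau-h\}\ge\tau/2.
\]
By the triangle inequality, the average of $\|\Phi(u)-\Phi(v)\|_J$ over
the two runs is at least $\tau/4$. Hence
$\Delta(u,v)\ge\tau/16\ge\delta/(256k)$.
\end{proof}

\subsubsection{Finding an ancestor which stays in the lists}

To use Lemma~\ref{L:Coin} we need an ancestor which stays in the lists
until the bags come very close to $u$. The next lemma provides one. It
involves no randomness.

Let $0,\dots,n$ be a rooted path and $u\in B_n$. Let $p_l$ be a point of
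$B_l$ nearest to $u$, and let
\[
r_0\ge r_1\ge\dots\ge r_n=0,\qquad r_l\ge d(u,B_l).
\]
If $r_j>0$, denote by $j^*$ the first index with $r_{j^*}\le\eta r_j$.
Then $j<j^*\le n$.

\begin{lemma}\label{L:Survive}
Suppose that $r>0$, $r_{j_0}\ge r$, and $d(u,B_a)\ge r$ for all $a<j_0$.
Then there is $j\ge j_0$ with $r_j\ge\theta r$ for which one of the
following holds:
\begin{itemize}
\item[\rm(i)] $j\in\cL_{j^*-1}$;
\item[\rm(ii)] $r_j\le r/2$, and there is $a\in\cL_{j^*-1}$, $a<j_0$,
such that no $q\in B_j$ satisfies $r_j/3\le d(p_j,q)\le4d(u,B_a)$.
\end{itemize}
\end{lemma}

\begin{proof}
Assume the contrary. The root belongs to all lists, so $j_0\ge1$. The
failure of (i) and Observation~\ref{O:Lists} give, for $1\le l\le n$,
\begin{equation}\label{E:Young}
b\ge j_0,\quad r_b\ge\theta r,\quad b\in\cL_{l-1}
\quad\Longrightarrow\quad r_l>\eta r_b,
\end{equation}
since otherwise $b^*\le l$ and $b\in\cL_{b^*-1}$. For $1\le i\le4m+5$ let
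$l_i$ be the first index with $r_{l_i}\le\eta^ir$. Then $l_i>j_0$, and
\eqref{E:Young} with $b=l_i-1$ shows that
\begin{equation}\label{E:Scales}
\eta^{i+1}r<r_{l_i}\le\eta^ir.
\end{equation}

For $l\ge j_0$ the sets $\{a\in\cL_l:a<j_0\}$ decrease with $l$, contain
the root, and have at most $m$ elements. Comparing them at the $m+1$
indices $l_5,l_9,\dots,l_{4m+5}$, we find $i$ with $5\le i\le4m+1$ such
that they equal one set $\cO$ for all $l_i\le l\le l_{i+4}$. Put
\[
a=\max\cO,\qquad\rho=d(u,B_a)\ge r,\qquad b=\min(\cL_{l_i}\setminus\cO).
\]
The node $b$ exists because $l_i\in\cL_{l_i}$. It satisfies
$j_0\le b\le l_i$, and so $r_b>\eta^{i+1}r\ge\theta r$.

We show by induction that $b\in\cL_j$ for $l_i\le j\le l_{i+2}$. Let
$l_i<j\le l_{i+2}$, and suppose that $b\in\cL_{j-1}$. By \eqref{E:Scales},
\[
\theta r\le\eta^{i+3}r<r_j\le\eta^5r\le r/2.
\]
In particular $j^*\le l_{i+4}$, so $a\in\cL_{j^*-1}$. Since (ii) fails,
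there is $q\in B_j$ such that $\ell=d(p_j,q)$ satisfies
$r_j/3\le\ell\le4\rho$.

One of the two radii \eqref{E:Radii} of the pair $p_j,q$ satisfies
\begin{equation}\label{E:Window}
2r_j/\eta\le\Lambda<\rho/2.
\end{equation}
Indeed, if $\eta\ell\ge2r_j/\eta$, take $\Lambda=\eta\ell\le4\eta\rho$.
Otherwise take $\Lambda=\eta^{-2}\ell$, for which
\[
\frac{2r_j}\eta\le\frac{r_j}{3\eta^2}\le\Lambda<\frac{2r_j}{\eta^4}
\le2\eta r<\frac\rho2.
\]

By \eqref{E:Young}, $d(p_j,B_b)\le r_j+r_b\le2r_j/\eta$. Every member
$a'$ of $\cL_{j-1}$ older than $b$ belongs to $\cL_{l_i}$, and hence to
$\cO$. By Observation~\ref{O:Sep} it satisfies
$d(p_j,B_{a'})\ge\rho-r_j\ge\rho/2$. In view of \eqref{E:Window}, $b$ is
the oldest member of $\cL_{j-1}\cup\{j\}$ whose bag is within distance
$\Lambda$ of $p_j$. Thus $b\in\cL_j$, which completes the induction.

Now \eqref{E:Young} with $l=l_{i+2}$ gives
$r_{l_{i+2}}>\eta r_b>\eta^{i+2}r$, contradicting \eqref{E:Scales}.
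\end{proof}

\subsubsection{The lower estimate}

Put $\gamma=\eta\theta$. In Cases 1 and 2 below we apply
Lemma~\ref{L:Coin} with $\delta=r_j/8$, where $r_j$ is a nonzero distance
between vertices, so that $\delta\ge32k$. We apply it to vertices within
distance $\eta r_j$ of $u$ and $v$. Since $\Delta\le Kd$, the conclusion
for $u$ and $v$ themselves is
\begin{equation}\label{E:Conclude}
\Delta(u,v)\ge\frac{r_j}{2^{11}k}-2K\eta r_j=\frac{r_j}{2^{12}k}\ge\eta r_j.
\end{equation}

\medskip\noindent{\bf Case 1: two vertices in one bag.} We prove that
\begin{equation}\label{E:Bag}
\Delta(u,v)\ge\frac\gamma3\,d(u,v)\qquad\text{if $u,v$ share a bag.}
\end{equation}
Let $u\ne v$, and take a rooted path with $u,v\in B_n$. Put $r=d(u,v)/3$
and $r_l=\max\{d(u,B_l),d(v,B_l)\}$. Let $j_0$ be the first index such
that $B_{j_0}$ is within distance $r$ of $u$ or of $v$. By \eqref{E:Slow},
only one vertex of $B_{j_0}$ is within distance $r$ of $\{u,v\}$, and it
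cannot be that close to both. Thus $r_{j_0}>r$, and Lemma~\ref{L:Survive}
applies.

Its alternative (ii) is impossible. Indeed, if $r_j\le r/2$ and $q$ is a
point of $B_j$ nearest to $v$, then $2r\le d(p_j,q)\le4r\le4d(u,B_a)$ for
all $a<j_0$. So there is $j\ge j_0$ with $r_j\ge\theta r$ and
$j\in\cL_{j^*-1}$.

This statement is symmetric in $u$ and $v$, so we may now assume that
$r_j=d(u,B_j)$. Then $\rho=d(v,B_j)\le r$. Parts (b) and (a) of
Lemma~\ref{L:Geom} give $d_j(u,v)\ge\rho/3$ and $d_j(u,v)\ge r_j-\rho$,
whence $d_j(u,v)\ge r_j/4$. Also $d_j(u,z)\ge r_j$ for $z\in B_j$.

Choose $u',v'\in B_{j^*}$ within distance $\eta r_j$ of $u,v$,
respectively. Since $d_j\le2d$, we have $d_j(u',z)\ge r_j/8$ for all
$z\in B_j\cup\{v'\}$. Apply Lemma~\ref{L:Coin}(B) to $u',v'$ and the path
$0,\dots,j^*$, with $a=j$. We get \eqref{E:Conclude}, and hence
\eqref{E:Bag}.

\medskip\noindent{\bf Case 2: the distance to a separating bag.} Let
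$u\in B_t$ and $v\in B_{t'}$, and let $s$ be the youngest common ancestor
of $t$ and $t'$. We prove that
\begin{equation}\label{E:Separator}
\Delta(u,v)\ge\gamma\,d(u,B_s).
\end{equation}
We may assume that $r=d(u,B_s)>0$. Apply Lemma~\ref{L:Survive} to the
rooted path ending at $t$, with $r_l=d(u,B_l)$ and with $j_0$ the index
of $s$. In alternative (i) put $a=j$ and use Lemma~\ref{L:Geom}(a). In
alternative (ii) use Lemma~\ref{L:Geom}(c). Either way we obtain
$j\ge j_0$ and $a\le j$ with
\[
r_j\ge\theta r,\qquad a\in\cL_{j^*-1},\qquad
d_a(u,z)\ge r_j/3\quad(z\in B_j).
\]
Choose $u'\in B_{j^*}$ with $d(u,u')\le\eta r_j$. Then
$d_a(u',z)\ge r_j/8$ for $z\in B_j$. Since $j\ge j_0$, the node $t'$ is
not a descendant of $j+1$. Lemma~\ref{L:Coin}(A), applied to $u',v$ and
the path $0,\dots,j^*$, gives \eqref{E:Conclude}, and hence
\eqref{E:Separator}.

\medskip\noindent{\bf The general case.} Let $u,v\in V$, let $s$ be as in
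Case 2, and let $u_0,v_0$ be points of $B_s$ nearest to $u,v$. By
\eqref{E:Separator} and its symmetric version,
\[
d(u,u_0)+d(v,v_0)\le\frac2\gamma\,\Delta(u,v).
\]
By \eqref{E:Bag} and Lemma~\ref{L:Upper},
\[
d(u_0,v_0)\le\frac3\gamma\,\Delta(u_0,v_0)
\le\frac3\gamma\Big(1+\frac{2K}\gamma\Big)\Delta(u,v).
\]
Adding these inequalities, we get
$d(u,v)\le11K\gamma^{-2}\Delta(u,v)$.

Finally, let $X$ be non-superreflexive. Proposition~\ref{P:Transfer} with
$\ep=\frac12$, together with Lemma~\ref{L:Upper}, yields $f:V\to X$ such
that
\[
\frac{\gamma^2}{22K}\,d(u,v)\le\|f(u)-f(v)\|\le2K\,d(u,v)\qquad(u,v\in V).
\]
So we may take $C(w)=44K^2\gamma^{-2}$. By \eqref{E:Const}, both $\log K$
and $\log(1/\eta)$ are $O(k\log k)$, and $\gamma=\eta^{8k^2+6}$. Hence
$\log C(w)=O(k^3\log k)$, and Theorem~\ref{T:Main} is proved.\qed

\end{document}
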